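\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\tl}[1]{\tilde{#1}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\cont}{cont}
\DeclareMathOperator{\dist}{dist}

\title[Non-Genericity of Singularities with Bounded Mean Curvature]{Non-Genericity of Mean Curvature Flow Singularities with Bounded Mean Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Stolarski showed that a mean curvature flow in $\R^N$, $N\ge8$, can become singular while its mean curvature stays bounded. We prove that this behavior is exceptional in $\R^8$ and $\R^9$, as well as in lower dimensions. For $N\le9$, the flow of almost every leaf of a foliation by closed hypersurfaces has unbounded mean curvature near each singular point of its first singular time. In every dimension, almost every leaf avoids bounded mean curvature singularities modeled on regular cones. For $N\le7$, the mean curvature attains the type I rate for all but countably many leaves.
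\end{abstract}

\maketitle

\section{Introduction}

Let $\{\Sigma(t)\}_{t\in[0,T)}$ be the maximal smooth solution of the mean curvature flow equation
$$\partial_t\mathbf F=\mathbf H$$
that starts from a closed hypersurface in $\R^N$. The time $T$ is finite, and the second fundamental form $A$ is unbounded as $t\nearrow T$ \cite{Hui84}. The extension problem \cite[Open Problem 2.4.10]{Man11} asks whether its trace $H$ is unbounded too.

Li and Wang \cite{LW19} proved that it is for embedded surfaces in $\R^3$. For $N\ge8$, Stolarski \cite{Sto23} showed that $H$ stays bounded along some of the singular solutions of Vel\'azquez \cite{V94}, and Liu \cite{Liu24} gave closed examples. For embedded hypersurfaces with $4\le N\le7$, a positive answer is conjectured. It is known under extra hypotheses, such as type I curvature \cite{LS10} or bounded Morse index \cite{Han25}.

The counterexamples are found by a shooting argument, so one may ask whether $H$ blows up for \emph{generic} initial data even in dimensions where the extension problem has a negative answer. We show that it does in the first two such dimensions.

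\begin{thm}\label{mainAbridged}
Let $3\le N\le9$ and let $\{\Sigma^s\}_{s\in I}$ be a smooth foliation of an open subset of $\R^N$ by closed hypersurfaces. For almost every $s$, the flow of $\Sigma^s$ has unbounded mean curvature in every neighborhood of every singular point of its first singular time.

In particular, the closed embedded hypersurfaces whose flows have bounded mean curvature form a meager set in the $C^\infty$ topology.
\end{thm}

Theorem \ref{mainFull} is a version valid in all dimensions. It shows, for example, that almost every leaf avoids bounded mean curvature singularities whose tangent cones are smooth away from the vertex, as they are in \cite{Sto23}. In the dimensions covered by the conjecture, a different argument gives a much smaller exceptional set and the optimal rate.

\begin{thm}\label{countAbridged}
If $3\le N\le7$, then all but countably many leaves satisfy
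$$\limsup_{t\nearrow T}\ \sqrt{T-t}\ \max_{\Sigma(t)}|H|>0.$$
\end{thm}

Theorem \ref{countFull} extends this to immersions. Neither theorem assumes anything about entropy, index, multiplicity or the type of the singularity. They do not settle the conjecture for every initial hypersurface when $4\le N\le7$, and they leave the generic problem open for $N\ge10$.

The use of one-sided perturbations goes back to Hardt and Simon \cite{HS85} and, for the flow, to Chodosh, Choi, Mantoulidis and Schulze \cite{CCMS}. The closest model for the proof of theorem \ref{mainAbridged} is the generic regularity theorem of Chodosh, Mantoulidis and Schulze \cite{CMS} for area minimizers; see also \cite{FRS}. As in their work, we compare the size of the union of the singular sets of all leaves with the rate at which the leaves separate. That rate is the one found by Simon \cite{Sim08} and Wang \cite{Wan24} for positive Jacobi fields on cones.

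Two difficulties are particular to the flow. First, time slices have no variational property, so their blow-up limits could be arbitrary stationary varifolds. When $H$ is bounded, however, an unstable region of size $r$ survives for a time comparable to $r$ and separates the leaves by a factor exponential in $1/r$. This forces stability for almost every leaf. Second, different leaves become singular at different times. The bound on $H$ makes time count as one dimension instead of two, which is what allows $N=9$.

Section \ref{sectFamilies} fixes notation. Section \ref{sectStable} records the results on minimal hypersurfaces that we use and states the main theorems in full. Section \ref{sectLimits} shows that blow-up limits are stable and regular. Section \ref{sectJacobi} studies the Jacobi operator on the tangent cones, and section \ref{sectCover} completes the proof of theorem \ref{mainAbridged}. Section \ref{sectPairs}, which is independent of the previous three, proves theorem \ref{countAbridged}. The appendices contain the equation for normal graphs and a list of constants.

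\section{Transverse Families of Mean Curvature Flows}\label{sectFamilies}

Write $N=n+1$ with $n\ge2$. Let $\Sigma$ be a closed $n$-manifold and $I$ an open interval.

\begin{definition}
A \emph{transverse family} is a smooth map $\mathbf F_0:\Sigma\times I\to\R^{n+1}$ such that each $\mathbf F_0(\cdot,s)$ is an immersion to which $\partial_s\mathbf F_0$ is nowhere tangent. It is a \emph{foliation} if $\mathbf F_0$ is injective.
\end{definition}

The hypersurfaces parallel to a closed embedded hypersurface, at small distances, form a foliation.

Let $\mathbf F^s:\Sigma\times[0,T_s)\to\R^{n+1}$ be the maximal solution of $\partial_t\mathbf F=H\nu$ starting from $\mathbf F_0(\cdot,s)$. Denote its image by $\Sigma^s(t)$ and its area measure by $\mu^s_t$. Time derivatives are taken at fixed points of $\Sigma$, so that
\begin{equation}\label{evol}
\begin{gathered}
\partial_tg=-2HA,\qquad \partial_td\mu=-H^2d\mu,\\
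\partial_tA=\nabla^2H-HA^2,\qquad \partial_tH=\Delta H+|A|^2H.
\end{gathered}
\end{equation}
The set $\{(s,t):t<T_s\}$ is open, and $\mathbf F^s$ depends smoothly on $s$ there. Orient the leaves so that $u\doteqdot\langle\partial_s\mathbf F^s,\nu\rangle$ is initially positive. This function solves
\begin{equation}\label{jacobi}
\partial_tu=\Delta u+|A|^2u .
\end{equation}

Our assertions are local in $s$. After shrinking $I$ and rescaling $s$, we may therefore assume that $I$ is bounded, that all flows lie in a fixed ball, and that
\begin{equation}\label{standing}
u\ge1,\qquad 0<T_-\le T_s\le T_+,\qquad \mu^s_t(B_r(x))\le\lambda r^n
\end{equation}
for all $s,t,x,r$. The first bound follows from the maximum principle, and the last from Huisken's monotonicity formula \cite{Hui90}.

\begin{lem}\label{volume}
For a foliation, any $t\ge0$ and any Borel set $E\subset\R^{n+1}$,
$$\int_{\{s\,:\,T_s>t\}}\int_{E}u\,d\mu_t^s\,ds\le|E|.$$
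Consequently almost every $s$ is \emph{tame}, by which we mean that $\int_0^{T_s}\!\int u\,d\mu^s_t\,dt<\infty$.
\end{lem}
\begin{proof}
By the avoidance principle, the map $(p,s)\mapsto\mathbf F^s(p,t)$ is injective. Its Jacobian is $u$. This proves the inequality, and integrating in $t$ gives the second statement.
\end{proof}

\begin{remark}
Sections \ref{sectLimits}--\ref{sectCover} concern a fixed foliation satisfying \eqref{standing}. We drop the index $s$ when it is clear, pass to subsequences without relabeling, and let the positive constants $c,C$ change from line to line.
\end{remark}

\subsection{Tangent Cones}\label{subsectCones}

A point $x$ is \emph{singular} for $\Sigma^s$ if $|A|$ is unbounded in $B_r(x)\times[0,T_s)$ for every $r>0$. Let $\cl S(s)$ be the set of singular points $x$ such that $|H|$ is bounded in $B_r(x)\times[0,T_s)$ for some $r>0$.

Suppose that $|H|\le\Lambda$ in $B_{1/\Lambda}(x)\times[0,T)$. For $\varphi\in C^1_c(B_{1/\Lambda}(x))$,
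\begin{equation}\label{static}
\Big|\frac{d}{dt}\int\varphi\,d\mu_t\Big|\le\int\big(\Lambda|D\varphi|+\Lambda^2|\varphi|\big)\,d\mu_t .
\end{equation}
So $\mu_t$ converges in this ball to a measure $\mu_T$. The monotonicity formula for the slices \cite[\S17]{Sim83} passes to the limit, and shows that
$$\Theta(x,r)\doteqdot e^{\Lambda r}r^{-n}\mu_T(B_r(x))$$
is nondecreasing in $r\in(0,1/\Lambda]$. Let $\Theta(x,0)$ be its limit as $r\searrow0$.

Put $\mu_{x,r}(E)\doteqdot r^{-n}\mu_T(x+rE)$. The subsequential limits of $\mu_{x,r}$ as $r\searrow0$ are the \emph{tangent cones} at $x$. They also describe the tangent flows, which are static \cite{Sto23b}. The \emph{spine} of a cone is the space of translations that preserve it. Let $\cl S^k(s)\subset\cl S(s)$ be the set of points at which every tangent cone has a spine of dimension at most $k$.

\section{Results on Stable Minimal Hypersurfaces}\label{sectStable}

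Let $\mathscr V$ be the class of stationary integral $n$-varifolds $V$ in $\R^{n+1}$ with the following two properties. First, $\|V\|(B_r(x))\le\lambda r^n$ for all $x$ and $r$. Second, outside a closed set of zero $\cl H^{n-2}$-measure, $\spt V$ is a smooth, embedded, two-sided, stable minimal hypersurface.

\begin{thm}[Schoen--Simon \cite{SS81}]\label{thmSS}
The class $\mathscr V$ is compact under varifold convergence. If $V_i\to V$ in $\mathscr V$, the convergence is smooth, with finite multiplicity, on compact sets disjoint from $\sing V$. Each $V\in\mathscr V$ has $\dim_{\cl H}\sing V\le n-7$, and $\sing V=\emptyset$ if $n\le6$.
\end{thm}

\begin{thm}[Ilmanen \cite{Ilm96}]\label{thmIlm}
If $V,V'\in\mathscr V$ and $\cl H^{n-2}(\spt V\cap\spt V')=0$, then the two supports are disjoint. If $\spt V$ is connected, then so is $\reg V$.
\end{thm}

\begin{thm}[Simons, Zhu \cite{Zhu}]\label{thmZhu}
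Let $\cl C\in\mathscr V$ be a non-flat cone and $\Gamma=\reg\cl C\cap\mathbb S^n$. Then
$$\sup_{0\ne\varphi\in C_c^\infty(\Gamma)}\frac{\int_\Gamma|A|^2\varphi^2-|\nabla\varphi|^2}{\int_\Gamma\varphi^2}\ge n-1.$$
\end{thm}

\begin{thm}[Schoen--Simon--Yau \cite{SSY}, Bellettini \cite{Bel}]\label{thmBel}
For $2\le n\le6$, a connected, properly immersed, two-sided, stable minimal hypersurface in $\R^{n+1}$ with Euclidean area growth is a hyperplane.
\end{thm}

For $n\ge7$, let $\kappa_n\in(1,2]$ be the smaller root of $\kappa(n-2-\kappa)=n-1$. We can now state our results in full.

\begin{thm}\label{mainFull}
For any foliation in $\R^{n+1}$ and almost every $s\in I$, the following hold.
\begin{enumerate}
\item Every tangent cone at a point of $\cl S(s)$ is a non-flat cone in $\mathscr V$. In particular, $\cl S(s)=\emptyset$ if $n\le6$, and $\cl S(s)=\cl S^{n-7}(s)$ if $n\ge7$.
\item If $n\ge7$, then $\cl S^1(s)=\emptyset$, and $\dim_{\cl H}\cl S^k(s)\le k-\kappa_n$ for $k\ge2$.
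\end{enumerate}
Hence $\cl S(s)=\emptyset$ if $n\le8$, and $\dim_{\cl H}\cl S(s)\le n-7-\kappa_n$ if $n\ge9$.
\end{thm}

\begin{thm}\label{countFull}
For any transverse family in $\R^{n+1}$ with $2\le n\le6$, there are at most countably many $s\in I$ such that
$$\lim_{t\nearrow T_s}\sqrt{T_s-t}\ \max_{\Sigma^s(t)}|H|=0.$$
\end{thm}

Round spheres show that the rate in theorem \ref{countFull} cannot be improved.

\section{Blow-Up Limits}\label{sectLimits}

\subsection{Pseudolocality}

The next lemma is a form of the two-sided, long-time pseudolocality theorem of Li and Wang \cite{LW19}.

\begin{lem}\label{pseudo}
There are positive constants $c,C_0,C_1,\dots$, depending only on $n$, with the following property. Let $\{\Sigma(t)\}_{t\in J}$ be a mean curvature flow of closed embedded hypersurfaces on an interval $J\ni0$. Assume that $|A|\le1$ on $\Sigma(0)\cap B_1$, and that $|H|\le h$ in $B_1\times J$, where $h\le c$ and $h|t|\le c$ on $J$. If $[t-1,t]\subset J$, then
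$$|\nabla^mA|\le C_m\quad\text{and}\quad|\nabla^mH|\le C_mh\qquad\text{on }\Sigma(t)\cap B_{1/2}.$$
\end{lem}
\begin{proof}
A point that lies in $B_{3/4}$ at some time stays within distance $c$ of its position at time $0$. Let $\mathbf F(p,t)\in B_{1/2}$, let $z=\mathbf F(p,0)$, and let $P$ be the affine tangent plane at $z$. For small $\sigma=\sigma(n)$, the component $D$ of $\mathbf F(\cdot,0)^{-1}(B_\sigma(z))$ containing $p$ is a graph. It lies within $C\sigma^2$ of $P$ and has area at most $(1+C\sigma^2)\omega_n\sigma^n$.

Take $c\le\sigma^2$. By \eqref{evol}, the area element at any time $t'\in J$ is at most $e^{c^2}$ times the one at time $0$. Thus $\mathbf F(D,t')$ has no boundary in $B_{\sigma-2c}(\mathbf F(p,t'))$, has area ratio at most $1+C\sigma$ there, and lies within $C\sigma^2$ of $P$.

Choose first $\sigma$ and then $c$ small. Allard's theorem \cite[\S24]{Sim83} then shows that, near $z$, these hypersurfaces are graphs with slope at most $1$ over one fixed disk in $P$. The interior estimates of Ecker and Huisken \cite{EH91} bound the derivatives of $A$. Linear interior estimates for the last equation in \eqref{evol} bound those of $H$.
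\end{proof}

\subsection{Stability}

The \emph{regularity scale} $\rho(y)\in[0,\infty]$ of a hypersurface or varifold is the supremum of the radii $r$ such that the support is smooth in $B_r(y)$ with $|A|\le1/r$. It is a $1$-Lipschitz function of $y\in\R^{n+1}$.

For $\Lambda\ge1$, let $\cl P_\Lambda$ be the set of pairs $(s,x)$ such that
$$\int_0^{T_s}\!\!\int u\,d\mu^s_t\,dt\le\Lambda\qquad\text{and}\qquad|H|\le\Lambda\ \text{ in }B_{1/\Lambda}(x)\times[0,T_s).$$

\begin{definition}
Fix $\Lambda$. A \emph{blow-up sequence} is a sequence of rescaled flows
$$\tl\Sigma_i(\tau)\doteqdot r_i^{-1}\big(\Sigma^{s_i}(t_i+r_i^2\tau)-y_i\big),$$
where $(s_i,x_i)\in\cl P_\Lambda$, $|y_i-x_i|\to0$, $T_-/2\le t_i<T_{s_i}$ and $r_i\to0$.
\end{definition}

These flows have $|H|\le\Lambda r_i$ on larger and larger balls. Along a subsequence, $\tl\Sigma_i(0)$ converges to a stationary integral varifold $V$, and its regularity scale $\rho_i$ converges to a function $\rho_\infty$. We call
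$$Z\doteqdot\{\rho_\infty=0\}$$
the \emph{concentration set}. Lemma \ref{pseudo} and \eqref{evol} give the following for every compact $K\subset\R^{n+1}\setminus Z$.
\begin{enumerate}
\item[(P1)] Near $K$, the slices $\tl\Sigma_i(0)$ converge smoothly, with finite multiplicity, to an embedded minimal hypersurface.
\item[(P2)] On the part of $\Sigma$ that is mapped into $K$ at $\tau=0$, the position, the metric and $A$ change by $O(r_i^{1/2})$ in every $C^m$ norm during the time interval $[-r_i^{-1/2},0]$.
\end{enumerate}

\begin{lem}\label{stable}
The hypersurface $\spt V\setminus Z$ satisfies $\int|A|^2\psi^2\le\int|\nabla\psi|^2$ for all compactly supported $\psi$. In particular, $V\in\mathscr V$ if $\cl H^{n-2}(Z)=0$.
\end{lem}
\begin{proof}
Otherwise there are $\psi\in C_c^\infty(\R^{n+1}\setminus Z)$ and $\delta>0$ with
$$\int\big(|A|^2\psi^2-|\nabla\psi|^2\big)\,d\|V\|=2\delta .$$
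Restrict $\psi$ to $\tl\Sigma_i(0)$ and regard it as a time-independent function on $\Sigma$. By (P1) and (P2), for large $i$ the same integral over $\tl\Sigma_i(\tau)$ is at least $\delta$ for $-r_i^{-1/2}\le\tau\le0$.

Put $J(\tau)\doteqdot\int_{\tl\Sigma_i(\tau)}\psi^2\log u$, which is nonnegative. By \eqref{jacobi},
\begin{align*}
J'&=\int\psi^2\big(\Delta\log u+|\nabla\log u|^2+|A|^2-H^2\log u\big)\\
&\ge\int\big(|A|^2\psi^2-|\nabla\psi|^2\big)-\Lambda^2r_i^2J\ \ge\ \delta-\Lambda^2r_i^2J .
\end{align*}
Hence $J\ge\frac\delta4r_i^{-1/2}$ on $[-1,0]$ for large $i$. Jensen's inequality now gives
$$\Lambda\ge\int_0^{T_{s_i}}\!\!\int u\,d\mu_t\,dt\ge c\,r_i^{n+2}\exp\big(c\,r_i^{-1/2}\big),$$
which is absurd for large $i$.

If $\cl H^{n-2}(Z)=0$, then $\R^{n+1}\setminus Z$ is connected and simply connected. So $\spt V\setminus Z$ is two-sided and $V\in\mathscr V$.
\end{proof}

\subsection{Regularity}

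Lemma \ref{stable} says nothing about the size of $Z$. We control it by examining the smallest scale at which $Z$ could be large. Define the tilt excess
$$E(y,\sigma)\doteqdot\min_{|e|=1}\ \sigma^{-n}\int\Big(1-\frac{|z-y|}\sigma\Big)_+\big(1-\langle\nu,e\rangle^2\big)\,d\|V\|(z).$$
It is jointly continuous in $y$, $\sigma$ and the varifold. For a set $X$, let $\cont X$ be the infimum of $\sum a_j^{n-2}$ over all countable covers of $X$ by open balls of radii $a_j$.

\begin{lem}\label{gap}
There are $\delta_0,\theta_0>0$, depending only on $n$ and $\lambda$, such that every $V\in\mathscr V$ has the following properties.
\begin{enumerate}
\item If $E(0,\sigma)\le\delta_0$ for all $\sigma\ge1$, then $\spt V$ is a (possibly empty) union of parallel hyperplanes.
\item $\cont\{y\in\overline B_1:\rho(y)\le2\theta_0\}<\frac12$.
\end{enumerate}
\end{lem}
\begin{proof}
We use theorem \ref{thmSS} throughout. Nonzero cones in $\mathscr V$ with $E(0,1)\to0$ subconverge smoothly to a hyperplane. So they are eventually smooth at the vertex, and hence flat. Thus, for small $\delta_0$, a nonzero $V$ as in (1) has a flat tangent cone at infinity. The blow-downs converge smoothly to it, so $V$ is smooth with $A\equiv0$.

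If (2) fails for every $\theta_0$, take counterexamples $V_i\to V$ with $\theta_0\to0$. Cover $\sing V\cap\overline B_1$ by finitely many open balls with $\sum a_j^{n-2}<\frac12$. On the rest of $\overline B_1$, the regularity scales of the $V_i$ have a uniform positive lower bound for large $i$. This is a contradiction.
\end{proof}

\begin{prop}\label{regular}
The limit $V$ of any blow-up sequence belongs to $\mathscr V$, and $Z=\sing V$.
\end{prop}
\begin{proof}
A \emph{descendant} of a blow-up sequence is obtained by recentering it at a bounded sequence of points and dilating by factors at least $1$. It is again a blow-up sequence.

\emph{Step 1: if the concentration sets of all descendants are $\cl H^{n-2}$-null, then $V\in\mathscr V$ and $Z=\sing V$.}
By lemma \ref{stable}, the limits of all descendants lie in $\mathscr V$. By (P1), $\sing V\subset Z$. Suppose that $y\in Z\cap\reg V$.

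Choose $L_i\to\infty$ with $L_i\rho_i(y)\to0$, and start from $z_i=y$. As long as some point within distance $L_i\rho_i(z_i)$ of $z_i$ has less than half the regularity scale, move $z_i$ to that point. The process stops because $\tl\Sigma_i(0)$ is smooth and closed. We obtain $z_i\to y$ such that $a_i\doteqdot\rho_i(z_i)\to0$ and $\rho_i\ge a_i/2$ on $B_{L_ia_i}(z_i)$.

Fix $\sigma_0$ such that $V$ has $E(y,\sigma)\le\delta_0/2$ for all $\sigma\le\sigma_0$. Let $\sigma_i\ge a_i$ be the least number such that $\tl\Sigma_i(0)$ has $E(z_i,\sigma)\le\delta_0$ for all $\sigma\in[\sigma_i,\sigma_0]$. Then $\sigma_i\to0$.

By lemma \ref{gap}(1), $\sigma_i^{-1}(\tl\Sigma_i(0)-z_i)$ subconverges to a union of parallel hyperplanes. Hence $E(z_i,\sigma_i)\to0$, and minimality forces $\sigma_i=a_i$. This descendant then has empty concentration set, so it converges smoothly and $|A|\to0$ on $B_2$. But its regularity scale at the origin is $1$, a contradiction.

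\emph{Step 2: along any blow-up sequence, for all large $i$,}
\begin{equation}\label{good}
\cont\{y\in B_1:\rho_i(y)\le\theta_0\}<\tfrac12 .
\end{equation}
Call a ball $B_a(z)$ \emph{good} for a hypersurface if
$$\cont\{y\in B_a(z):\rho(y)\le\theta_0a\}<\tfrac12a^{n-2}.$$
Suppose that $B_{r_i}(y_i)$ is not good for $\Sigma^{s_i}(t_i)$, for infinitely many $i$. Choose $L_i\to\infty$ with $L_ir_i\to0$.

As long as there is a ball that is not good, has radius at most $r_i/2$ and has center within $L_ir_i$ of $y_i$, replace $B_{r_i}(y_i)$ by it. The process stops, because all sufficiently small balls are good for a smooth closed hypersurface. The center moves by $o(1)$ in total. We obtain a blow-up sequence for which \eqref{good} fails, while all balls of radius at most $\frac12$ centered in $B_{L_i}$ are good for $\tl\Sigma_i(0)$.

Let $Z'$ be the concentration set of a descendant. On $Z'$, the regularity scales of that descendant tend to $0$ locally uniformly. Therefore
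\begin{equation}\label{halving}
\cont(Z'\cap B_a(z))<\tfrac12a^{n-2}\qquad\text{for all }z\text{ and all }a\le\tfrac12 .
\end{equation}
Applying \eqref{halving} repeatedly to the balls of a cover gives $\cl H^{n-2}(Z')=0$.

By step 1, $V\in\mathscr V$ and the convergence is smooth off $\sing V$. So $\rho_\infty$ is at least the regularity scale of $V$. Lemma \ref{gap}(2) now gives \eqref{good}, a contradiction.

\emph{Step 3.} Apply step 2 to recentered and rescaled copies of an arbitrary blow-up sequence. This gives \eqref{halving} for its concentration set. Hence every blow-up sequence has $\cl H^{n-2}(Z)=0$, and step 1 applies.
\end{proof}

\begin{lem}\label{cones}
Consider a blow-up sequence centered at singular points $y_i=x_i$. Assume that $(T_{s_i}-t_i)/r_i\to0$ and that $\Theta(x_i,Rr_i)-\Theta(x_i,0)\to0$ for every $R$. Then $V$ is a non-flat cone in $\mathscr V$, and $\mu_{x_i,r_i}\to\|V\|$.
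\end{lem}
\begin{proof}
The convergence of the measures follows from \eqref{static} and \eqref{standing}. Hence $R^{-n}\|V\|(B_R)$ is constant, and the stationary varifold $V$ is a cone.

Suppose that $0\notin Z$. Since $(T_{s_i}-t_i)/r_i\to0$, lemma \ref{pseudo} would bound $|A|$ near $x_i$ up to time $T_{s_i}$. This is impossible because $x_i$ is singular. So $0\in Z=\sing V$.
\end{proof}

If $s$ is tame and $x\in\cl S(s)$, then $(s,x)\in\cl P_\Lambda$ for some $\Lambda$, and lemma \ref{cones} applies with $(s_i,x_i)=(s,x)$. The spine of a non-flat cone lies in its singular set. So theorem \ref{thmSS} and lemma \ref{volume} prove part (1) of theorem \ref{mainFull}. In the next two sections $n\ge7$.

\section{The Jacobi Operator on the Tangent Cones}\label{sectJacobi}

\subsection{Growth of $u$}

It matters that the following bound holds for a time $r^{1+\epsilon}$, which is much longer than the parabolic time $r^2$.

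\begin{prop}\label{growth}
Let $s$ be tame, $x\in\cl S(s)$, $0<\kappa<\kappa_n$ and $0<\epsilon<1$. For all sufficiently small $r$,
$$m(r)\doteqdot\inf\big\{u(z,t):z\in\Sigma(t)\cap B_r(x),\ T-r^{1+\epsilon}\le t<T\big\}\ge r^{-\kappa}.$$
\end{prop}
\begin{proof}
Fix $\kappa<\kappa'<\kappa''<\kappa_n$. We claim that every sequence $r_i\to0$ has a subsequence along which
\begin{equation}\label{claim}
m(\theta r_i)\ge\theta^{-\kappa'}m(r_i)\qquad\text{for some fixed }\theta\in(0,\tfrac12].
\end{equation}
Granting this, there is $\theta_1>0$ such that every small $r$ satisfies the same inequality for some $\theta\in[\theta_1,\frac12]$. Since $m\ge1$ is nonincreasing, iteration gives $m(r)\ge cr^{-\kappa'}$, which suffices.

\emph{Step 1: a subsolution on the cone.}
We may assume that $\mu_{x,r_i}$ converges to a non-flat cone $\cl C\in\mathscr V$. Its regular link $\Gamma$ is connected by theorem \ref{thmIlm}. Choose $R>1$ and a compact set $\Gamma'\subset\Gamma$ such that $K\doteqdot\{a\omega:R^{-1}\le a\le R,\ \omega\in\Gamma'\}$ satisfies
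\begin{equation}\label{tail}
\int_{\cl C\setminus K}(4\pi)^{-n/2}e^{-|y-z|^2/4}\,d\|\cl C\|(y)<\tfrac14\qquad\text{for all }|z|\le1 .
\end{equation}
Since $\kappa''<\kappa_n$, we have $\kappa''(n-2-\kappa'')<n-1$. So theorem \ref{thmZhu} provides a smooth connected domain $D\Subset\Gamma$ containing $\Gamma'$, whose first Dirichlet eigenfunction $0<\varphi\le1$ satisfies
$$\Delta_\Gamma\varphi+|A|^2\varphi=\big(\kappa''(n-2-\kappa'')+\delta\big)\varphi\qquad\text{with }\delta>0 .$$

Let $\theta<1/(4R)$ and $\sigma=\theta/(2R)$. On $W\doteqdot\{a\omega:\sigma\le a\le\frac12,\ \omega\in\overline D\}$, define
$$b(a\omega)\doteqdot a^{-\kappa''}\Big(1-(\sigma/a)^{n-2-2\kappa''}\Big)\varphi(\omega).$$
Then $(\Delta_{\cl C}+|A|^2)b=\delta a^{-2}b\ge4\delta b$. We have $b\le4$ on $\{a=\frac12\}$ and $b=0$ on the rest of $\partial W$. Moreover, $b\ge c_1\theta^{-\kappa''}$ on $\theta K$, with $c_1>0$ independent of $\theta$.

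\emph{Step 2: comparison away from $\sing\cl C$.}
Pick a point $(z_i,t_i')$ in the set defining $m(\theta r_i)$ at which $u\le2m(\theta r_i)$. Blow up at scale $r_i$ about $x$ and $t_i\doteqdot t_i'-\theta^2r_i^2$. By lemma \ref{cones} and proposition \ref{regular}, the limit is $\cl C$ and $Z=\sing\cl C$.

Put $u_i\doteqdot u/m(r_i)$. Fix $L$ with $e^{-\delta L}\max b<1$. For large $i$ we have $(\theta r_i)^{1+\epsilon}+(L+1)r_i^2\le r_i^{1+\epsilon}$, so $u_i\ge1$ in $B_1\times[-L,0]$.

Pull $b$ back by nearest point projection to the sheets of $\tl\Sigma_i(0)$ over $W$, and regard it as independent of time. By (P1) and (P2),
$$(\Delta+|A|^2)b\ge4\delta b-o(1)\qquad\text{for }-L\le\tau\le0 .$$
The function $f\doteqdot u_i-\frac18e^{\delta\tau}b$ is positive on the parabolic boundary. At a first zero of $f$ we would have $b\ge8$, and hence, for large $i$,
$$(\partial_\tau-\Delta-|A|^2)f\ge\tfrac18e^{\delta\tau}\big(3\delta b-o(1)\big)>0 .$$
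This is impossible at a first zero. Therefore $u_i\ge M\doteqdot\frac18c_1\theta^{-\kappa''}$ on the part of $\tl\Sigma_i(0)$ over $\theta K$.

\emph{Step 3: a bound at all points.}
For any $q>0$, the function $\exp(-qu_i/M)\le1$ is a subsolution of the heat equation along the flow. Apply the weighted monotonicity formula \cite[Chapter 4]{Eck04} from $\tau=0$ to $\tau=\theta^2$, centered at the rescaled point $z_i$. By \eqref{tail} and \eqref{standing},
$$\exp\big(-qu_i(z_i,t_i')/M\big)\le C(n)\lambda e^{-q}+\tfrac14+o(1).$$
For a suitable $q=q(n,\lambda)$, the right-hand side is less than $e^{-1}$ for large $i$. Thus
$$2m(\theta r_i)\ge\frac{c_1}{8q}\,\theta^{-\kappa''}m(r_i).$$
Since $c_1$ and $q$ do not depend on $\theta$, a small $\theta$ gives \eqref{claim}.
\end{proof}

\subsection{A Frankel-Type Lemma}

Say that two varifolds \emph{do not cross} if they have no transverse intersection at a common regular point. This property is preserved under limits that are smooth on the regular parts. The next lemma is the analogue for $\mathscr V$ of a fact about minimizing cones used in \cite{CMS}.

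\begin{lem}\label{frankel}
Let $\cl C,\cl C'\in\mathscr V$ be non-flat cones. If $\cl C$ and $\cl C'+y$ do not cross, then $y$ lies in the spine of $\cl C$.
\end{lem}
\begin{proof}
Identify the cones with their supports. This is harmless, since the multiplicity is constant on the connected regular part.

Two translated cones that do not cross are either equal or disjoint. Indeed, near a common regular point their difference solves a linear elliptic equation and has no nondegenerate zero. By the Hopf lemma it vanishes identically. The regular parts stay connected when an $\cl H^{n-2}$-null closed set is removed, so the cones are then equal. If there is no common regular point, they are disjoint by theorem \ref{thmIlm}.

If $\cl C=\cl C'+y$, then $\cl C$ is invariant under dilations about both $0$ and $y$. So $y$ lies in the spine.

Otherwise, by scaling, $\cl C$ and $\cl C'+ay$ are disjoint for all $a>0$. Letting $a\to0$, we see that $\cl C$ and $\cl C'$ do not cross. Both contain $0$, so $\cl C'=\cl C$.

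Thus $\cl C$ is disjoint from $\cl C+ay$ for all $a>0$. Write both locally as graphs and let $a\to0$. The Jacobi field $\langle\nu,y\rangle$ then does not change sign near any regular point. Nor can it vanish on an open set, since $\cl C$ would then meet its small translates. By the strong maximum principle it has no zeros.

So $|\langle\nu,y\rangle|$ is a positive solution of $\Delta_\Gamma\varphi+|A|^2\varphi=0$ on the link. By \cite{FCS80}, the supremum in theorem \ref{thmZhu} is then at most $0$, a contradiction.
\end{proof}

\section{Blow-Up of $H$ for Almost Every Leaf}\label{sectCover}

Fix $k\ge0$, $0<\kappa<\kappa_n$ and $0<\epsilon<1$. Fix also a metric for weak convergence on the compact space of Radon measures satisfying the area bound in \eqref{standing}.

For $\eta>0$ and $r_0\le1/\Lambda$, let $\cl Q=\cl Q(\Lambda,\eta,r_0)$ be the set of pairs $(s,x)\in\cl P_\Lambda$ with $x\in\cl S^k(s)$ such that
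\begin{enumerate}
\item[(a)] $\Theta(x,r_0)-\Theta(x,0)\le\eta$;
\item[(b)] for $r\le r_0$, the measure $\mu_{x,r}$ has distance at least $1/\Lambda$ from every measure that is invariant under a $(k+1)$-dimensional space of translations;
\item[(c)] $m(r)\ge r^{-\kappa}$ for $r\le r_0$.
\end{enumerate}
The tangent cones at a point form a compact set. Together with proposition \ref{growth}, this gives the following. For any choice of $\eta=\eta(\Lambda)>0$, the countably many sets $\cl Q(\Lambda,\eta(\Lambda),1/j)$, with integers $j\ge\Lambda\ge1$, cover
$$\{(s,x):s\text{ is tame and }x\in\cl S^k(s)\}.$$

A \emph{cell of size $r$} is a subset of $\cl Q$ in which any two pairs satisfy
$$|x-x'|\le r\qquad\text{and}\qquad|T_s-T_{s'}|\le r^{1+\epsilon}.$$

\begin{lem}\label{spine}
Given $\Lambda$ and $\theta>0$, there is $\eta>0$ with the following property. For any $r_0$ and any cell of size $r\le\eta r_0$, the points $x$ of the cell lie within $\theta r$ of an affine subspace of dimension at most $k$.
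\end{lem}
\begin{proof}
Otherwise take counterexamples with $\eta_i\to0$ and sizes $r_i\to0$. Pick a pair $(s_i,x_i)$ in each cell. By (a) and lemma \ref{cones}, $\mu_{x_i,r_i}$ subconverges to a non-flat cone $\cl C\in\mathscr V$. By (b), its spine $\Pi$ has dimension at most $k$.

So the $i$th cell contains a pair $(s_i',x_i')$ such that, along a subsequence, $(x_i'-x_i)/r_i\to y$ with $\dist(y,\Pi)\ge\theta$.

Let $t_i\doteqdot\min\{T_{s_i},T_{s_i'}\}-r_i^2$. By lemma \ref{cones}, the slices
$$r_i^{-1}\big(\Sigma^{s_i}(t_i)-x_i\big)\qquad\text{and}\qquad r_i^{-1}\big(\Sigma^{s_i'}(t_i)-x_i\big)$$
subconverge to $\cl C$ and to a translated non-flat cone $\cl C'+y$. The convergence is smooth on the regular parts. The two slices are embedded, and they are equal or disjoint, so the limits do not cross. Lemma \ref{frankel} gives $y\in\Pi$, a contradiction.
\end{proof}

\begin{lem}\label{measure}
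For small $r$, the parameters $s$ occurring in a cell of size $r$ lie in a measurable set $G$ with $|G|\le Cr^{1+\kappa}$.
\end{lem}
\begin{proof}
Let $t_*\doteqdot\inf T_s-r^{1+\epsilon}$, with the infimum taken over the cell. Let $B$ be the ball of radius $3r$ about one of the points of the cell.

For $(s,x)$ in the cell, $0<T_s-t_*\le(2r)^{1+\epsilon}$. So (c) gives $u\ge(2r)^{-\kappa}$ on $\Sigma^s(t_*)\cap B_{2r}(x)\subset B$.

The flow reaches $x$ at time $T_s$, and it moves with speed at most $\Lambda$ near $x$. Hence $\Sigma^s(t_*)$ meets $B_r(x)$, and the monotonicity formula gives $\mu^s_{t_*}(B_{2r}(x))\ge cr^n$. Thus $s$ lies in
$$G\doteqdot\Big\{s:T_s>t_*,\ \int_Bu\,d\mu^s_{t_*}\ge c\,r^{n-\kappa}\Big\}.$$
By lemma \ref{volume}, $c\,r^{n-\kappa}|G|\le|B|$.
\end{proof}

\begin{proof}[Proof of theorem \ref{mainFull}]
Part (1) was proved in section \ref{sectLimits}. For part (2), take $\eta(\Lambda)$ from lemma \ref{spine}, with $\theta\in(0,1)$ to be chosen.

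A cell of size $r\le\eta r_0$ is then a union of at most $C(n)\theta^{-k}\theta^{-1-\epsilon}$ cells of size $\theta r$. The factor $\theta^{-k}$ comes from subdividing in space and $\theta^{-1-\epsilon}$ from subdividing in time. Choose $\theta$ with $C(n)\le\theta^{-\epsilon}$. By induction, $\cl Q$ is a union of at most $Cr_\ell^{-k-1-2\epsilon}$ cells of size $r_\ell\doteqdot\theta^\ell\eta r_0$.

Let $N_\ell(s)$ be the number of these cells whose set $G$ contains $s$. By lemma \ref{measure},
$$\int_IN_\ell\,ds\le Cr_\ell^{\kappa-k-2\epsilon}\qquad\text{for large }\ell .$$
If $\alpha\ge0$ and $\alpha>k+2\epsilon-\kappa$, it follows that $r_\ell^\alpha N_\ell(s)\to0$ for almost every $s$.

The set $\{x:(s,x)\in\cl Q\}$ is covered by $N_\ell(s)$ sets of diameter at most $r_\ell$. So it is $\cl H^\alpha$-null, and it is empty if $\alpha=0$ is allowed. Take the union over the countably many sets $\cl Q$, and then let $\epsilon\searrow0$ and $\kappa\nearrow\kappa_n$ along a sequence. Since $\kappa_n>1$, the value $\alpha=0$ is allowed when $k\le1$. This proves (2).
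\end{proof}

\begin{proof}[Proof of theorem \ref{mainAbridged}]
The first statement is the case $n\le8$ of theorem \ref{mainFull}.

For the second, consider the set of embeddings whose flows have $|H|\le\Lambda$ throughout their existence. By continuous dependence on initial data, this set is closed. By the first statement applied to parallel hypersurfaces, it has empty interior. Now take the union over $\Lambda\in\mathbb N$.
\end{proof}

\section{Estimates for Pairs of Flows}\label{sectPairs}

Theorem \ref{countFull} rests on one fact. When $n\le6$, a singular flow with small mean curvature cannot have a second flow with small mean curvature close by on one side. We will blow up the distance between the two flows to obtain a positive Jacobi field. The limit is not obviously complete, and the next lemma shows that it is.

\subsection{A Completeness Lemma}

\begin{lem}\label{proper}
Let $f:\Omega^n\to\R^{n+1}$ be a minimal immersion such that each $f^{-1}(B_R)$ has finite area. Let $U>0$ be a smooth superharmonic function on $\Omega$. Assume that
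\begin{enumerate}
\item $\{U\ge a\}\cap f^{-1}(\overline B_R)$ is compact for all $a,R>0$, and
\item $|\nabla U|^2\le CU$ on $\{U\le1\}$.
\end{enumerate}
Then $f$ is proper.
\end{lem}
\begin{proof}
Let $\psi\in C_c^\infty(\R^{n+1})$ with $|\psi|\le1$, and let $\chi\doteqdot\min\{1,(U/\delta-1)_+\}$ with $\delta<\frac12$. By (1), we may test $-\Delta U\ge0$ against $\psi^2\chi/(U+a)$. Using (2), we get
$$\frac12\int\psi^2\chi\frac{|\nabla U|^2}{(U+a)^2}\le2\int|\nabla\psi|^2+\frac{2C}a\,\big|\{\delta<U<2\delta\}\cap\spt\psi\big|.$$
The last term tends to $0$ as $\delta\to0$, because the area is finite. Letting $a\to0$ afterwards shows that $\nabla\log U\in L^2(f^{-1}(B_R))$ for all $R$.

Hence the cutoff functions $\zeta_j\doteqdot\min\{1,(j+\log U)_+\}$ increase to $1$ and satisfy $\nabla\zeta_j\to0$ in $L^2(f^{-1}(B_R))$. By (1), they have compact support in each $f^{-1}(\overline B_R)$.

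For $a\le1$, the function $\phi\doteqdot(1-U/a)_+$ is bounded and subharmonic, with bounded gradient. Inserting $\zeta_j$ and letting $j\to\infty$ gives
$$\int\operatorname{div}_\Omega(\phi X)=0\qquad\text{and}\qquad\int\langle\nabla\phi,\nabla\gamma\rangle\le0$$
for all compactly supported $C^1$ vector fields $X$ and functions $\gamma\ge0$ on $\R^{n+1}$. These two facts are all that the proof of the mean value inequality uses \cite[\S17]{Sim83}. So for $q\in f^{-1}(\overline B_R)$,
$$\omega_n\phi(q)\le\int_{f^{-1}(B_1(f(q)))}\phi\le\big|\{U<a\}\cap f^{-1}(B_{R+1})\big|.$$
For small $a$, the right-hand side is less than $\omega_n/2$. Then $U\ge a/2$ on $f^{-1}(\overline B_R)$, and this set is compact by (1).
\end{proof}

\subsection{The Distance Between Two Flows}

Let $\mathbf F$ be a flow of closed immersed hypersurfaces on $[-3,0)$, and let $B_t(p,a)$ denote its intrinsic balls at time $t$. For $t\ge-2$, let $r(p,t)$ be the supremum of the numbers $a\le1$ such that $|A|\le1/a$ on
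$$P(p,t;a)\doteqdot B_t(p,a)\times[t-a^2,t].$$
The function $r$ is positive and continuous, and it is $1$-Lipschitz in $p$. By \cite{EH91}, the derivatives of $A$ satisfy scale-invariant bounds on $P(p,t;r/2)$.

\begin{prop}\label{pair}
For $2\le n\le6$ and $\lambda>0$, there is $\epsilon>0$ with the following property. Let $\mathbf F$ and $\mathbf F'$ be mean curvature flows of closed, two-sided, immersed hypersurfaces in $\R^{n+1}$, defined on $[-3,0)$. Assume that
\begin{enumerate}
\item $\mathbf F$ satisfies the area bound in \eqref{standing};
\item $|H|,|H'|\le\epsilon/\sqrt{-t}$;
\item for $-2\le t\le-1$, $\mathbf F'$ is a reparametrization of $\mathbf F+v\nu$, where $0<v\le\epsilon r^2$ and $|\nabla v|\le\epsilon$.
\end{enumerate}
Then the second fundamental form of $\mathbf F$ is bounded on $[-3,0)$.
\end{prop}
\begin{proof}
Suppose that there is a sequence of counterexamples with $\epsilon\to0$. We suppress its index. Put $\eta\doteqdot\sqrt\epsilon$ and $\ell(t)\doteqdot\sqrt{-t}$. Let $[-2,t_*)$ be the largest interval on which $\mathbf F'$ is a normal graph over $\mathbf F$ with
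\begin{equation}\label{boot}
0<v<\frac{\eta r^2}{\max\{r,\ell\}}\qquad\text{and}\qquad|\nabla v|<1 .
\end{equation}
Then $t_*>-1$, and \eqref{boot} implies $v<\eta r$.

\emph{Step 1: the upper bound for $v$ is attained.}
Linear interior estimates give $|\nabla H|\le C\epsilon/(r\ell)$. So \eqref{graphSpeed} yields
\begin{equation}\label{speed}
|\partial_tv|\le C\epsilon/\ell\qquad\text{on }[-2,t_*).
\end{equation}
Let $-1\le t<t_*$ and $r=r(p,t)$. On $B_t(p,r)$ we have $v(\cdot,t)\le2\eta r$. By \eqref{speed}, $v\le C\eta r$ on $P(p,t;r)$. The interior estimate \eqref{graphEst} therefore improves the gradient bound to
\begin{equation}\label{grad}
|\nabla v|\le C\eta ,
\end{equation}
and it bounds all higher derivatives in terms of $r$.

By appendix \ref{appGraph}, $\min v(\cdot,t)$ is nondecreasing. On the other hand, $v<\eta r$, and $\inf r=0$ on $[-2,0)$ because the curvature is unbounded. Hence $t_*<0$.

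At time $t_*$ the graph representation persists, $v$ is positive, and \eqref{grad} holds. So the upper bound for $v$ in \eqref{boot} must be attained at some point $(p_*,t_*)$. Put $r_*\doteqdot r(p_*,t_*)$. By (3) and \eqref{speed},
$$\eta r_*^2\le v(p_*,t_*)\le C\epsilon ,$$
so $r_*\to0$.

\emph{Step 2: rescaling.}
Rescale both flows parabolically by $1/r_*$ about $(\mathbf F(p_*,t_*),t_*)$, and call the new time $\tau\le0$. We keep the names $r$, $v$ and $\ell$ for the rescaled quantities. Then
$$r(p_*,0)=1,\qquad \ell(\tau)=\sqrt{\ell_*^2-\tau},\qquad v(p_*,0)=\frac{\eta}{\max\{1,\ell_*\}},$$
where $\ell_*\doteqdot\ell(0)$. Put $U\doteqdot v/v(p_*,0)$. By \eqref{boot},
$$U\le r^2\,\frac{\max\{1,\ell_*\}}{\max\{r,\ell(\tau)\}}.$$
Together with \eqref{speed} and (2), this gives, on any bounded time interval,
\begin{gather}
U\le\max\{r,r^2\}\ \text{ for }\tau\le0,\qquad U\le r^2\ \text{ for }\tau\le-1,\label{Ubound}\\
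|\partial_\tau U|\le C\eta\max\{1,|\tau|^{-1/2}\},\qquad|H|\le\epsilon|\tau|^{-1/2}.\label{Ustatic}
\end{gather}

\emph{Step 3: the limit at $\tau=-1$.}
Consider points $q$ at which $U(q,-1)$ converges to some $a\in(0,\infty)$, and put $\sigma\doteqdot\frac12\min\{1,\sqrt a\}$. By \eqref{Ubound}, $|A|\le1/\sigma$ on $P(q,-1;\sigma)$. By \eqref{grad} and \eqref{speed}, $v$ and $\nabla v$ tend to $0$ there.

So on the half-size cylinder, $U$ is a positive solution of the linear equation \eqref{graphLin}, whose coefficients converge to those of \eqref{jacobi}. The parabolic Harnack inequality bounds $U$ by $Ca$ at slightly earlier times. By \eqref{Ustatic}, the same bound holds up to $\tau=-1$. Interior estimates now give
\begin{equation}\label{Uder}
|\nabla^mU|\le C_ma\sigma^{-m}\qquad\text{on }B_{-1}(q,c\sigma).
\end{equation}
In particular $U\ge a/2$ on such a ball, after decreasing $c$.

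We have $U(p_*,-1)\to1$. For each $j$, consider the points that can be joined to $p_*$ by a path of length at most $j$ in $\{U(\cdot,-1)\ge1/j\}$. On uniform neighborhoods of these sets, the immersion and $U$ are bounded in every $C^m$ norm. A diagonal argument yields a connected, two-sided, possibly incomplete limit $f:\Omega\to\R^{n+1}$ and a limit function $U>0$ on $\Omega$.

By \eqref{Ustatic}, $f$ is minimal and $\Delta U+|A|^2U=0$. The area bound passes to $f$, and \eqref{Uder} gives $|\nabla U|^2\le CU$ on $\{U\le1\}$.

Each point of $\{U\ge a\}$ is the center of a compact ball in $\Omega$ whose radius, curvature and area are controlled by $a$. By the area bound, finitely many such balls cover $\{U\ge a\}\cap f^{-1}(\overline B_R)$. So this set is compact.

Lemma \ref{proper} now shows that $f$ is proper. It is stable because it carries a positive Jacobi field \cite{FCS80}. By theorem \ref{thmBel}, it is a hyperplane. The positive harmonic function $U$ is then identically $1$.

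\emph{Step 4: the contradiction.}
By step 3, $U\to1$ and $|A|\to0$ on $B_{-1}(p_*,4)$ at time $\tau=-1$. By \eqref{Ustatic}, $U\to1$ on $B_{-1}(p_*,4)\times[-4,0]$. By \eqref{Ubound}, $r\ge\frac12$ on this set.

Interior estimates then give $|H|+|\nabla^2H|\le C\epsilon|\tau|^{-1/2}$ there. By \eqref{evol}, the metric and $A$ change by $o(1)$ during $[-4,0]$. So $|A|\to0$ on $P(p_*,0;2)$. This contradicts $r(p_*,0)=1$.
\end{proof}

\begin{proof}[Proof of theorem \ref{countFull}]
We may assume \eqref{standing}. Take $\epsilon$ from proposition \ref{pair}, and suppose that the exceptional set is uncountable. Then there are $\sigma>0$ and an uncountable set $S\subset I$ such that, for $s\in S$,
$$T_s>4\sigma\qquad\text{and}\qquad|H|\le\epsilon(T_s-t)^{-1/2}\ \text{ for }t\ge T_s-4\sigma .$$
The uncountable set $\{(s,T_s):s\in S\}\subset\R^2$ has a non-isolated point. So there are $s_i,s_\infty\in S$ with $s_i\ne s_\infty$, $s_i\to s_\infty$ and $T_{s_i}\to T_{s_\infty}$.

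Of the two flows $\mathbf F^{s_i}$ and $\mathbf F^{s_\infty}$, let $\mathbf F$ be one with the smaller maximal time $T$, and let $\mathbf F'$ be the other. For large $i$, both satisfy $|H|\le\epsilon(T-t)^{-1/2}$ on $[T-3\sigma,T)$.

On $[0,T-\sigma]$, both flows converge smoothly to $\mathbf F^{s_\infty}$. There $\mathbf F'$ is the normal graph over $\mathbf F$ of
$$v=\pm(s_i-s_\infty)(u+o(1)).$$
After reversing $\nu$ if necessary, $v$ is positive, and it tends smoothly to $0$.

Translate $T$ to $0$ and rescale $\sigma$ to $1$. For large $i$, proposition \ref{pair} bounds the curvature of $\mathbf F$ up to its maximal time, which is impossible.
\end{proof}

\subsection{The Remaining Cases}

We do not know whether the countable exceptional set in theorem \ref{countAbridged} can be nonempty. The restriction $N\le9$ in theorem \ref{mainAbridged} comes from the inequality $n-7<\kappa_n$. In $\R^{10}$, the exponents are exactly borderline for the product of the Simons cone with $\R^2$. A similar borderline case for area minimizers in $\R^{11}$ is treated in \cite{CMSW}, but we have not adapted that argument to the flow.

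\appendix

\section{Computations for Normal Graphs}\label{appGraph}

Let $\mathbf F$ solve $\partial_t\mathbf F=H\nu$, with $A_{ij}=\langle\nabla_i\nabla_j\mathbf F,\nu\rangle$. Let $\mathbf G=\mathbf F+v\nu$, where $|v||A|\le\frac12$ and $|\nabla v|\le1$. Put $w\doteqdot(\mathrm{Id}-vA)^{-1}\nabla v$.

The metric, unit normal and second fundamental form of $\mathbf G$ are given by
$$g'=(\mathrm{Id}-vA)^2+dv\otimes dv,\qquad\nu'=\frac{\nu-w}{\sqrt{1+|w|^2}},$$
$$\sqrt{1+|w|^2}\,A'_{ij}=\nabla_i\nabla_jv+(A-vA^2)_{ij}+\big(v_iA_{jk}+v_jA_{ik}+v\nabla_iA_{jk}\big)w^k .$$
Since $\partial_t\nu=-\nabla H$, we have $\partial_t\mathbf G=(H+\partial_tv)\nu-v\nabla H$. So $\mathbf G$ is a reparametrized mean curvature flow exactly when
\begin{equation}\label{graphSpeed}
\partial_tv=\sqrt{1+|w|^2}\,H'-H-v\langle\nabla H,w\rangle .
\end{equation}

Substituting $H'=g'^{ij}A'_{ij}$ puts this equation in the form
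\begin{equation}\label{graphLin}
\partial_tv=g'^{ij}\nabla_i\nabla_jv+\langle\beta,\nabla v\rangle+\gamma v .
\end{equation}
Here $\beta$ and $\gamma$ are smooth functions of $v,\nabla v,A,\nabla A$. They equal $0$ and $|A|^2$, respectively, when $v$ and $\nabla v$ vanish.

At a spatial minimum of $v>0$, the formulas above give
$$\partial_tv\ge\sum_j\frac{vk_j^2}{1-vk_j}\ge0,$$
where the $k_j$ are the principal curvatures of $\mathbf F$. So $\min v$ is nondecreasing.

Suppose finally that $|A|\le1/a$, $|v|\le a/2$ and $|\nabla v|\le1$ on $P(p,t;a)$. Then the equation is uniformly parabolic and quasilinear. The interior H\"older estimate for the gradient \cite[Chapter VI, Theorem 1.1]{LSU}, followed by Schauder estimates for \eqref{graphLin}, gives
\begin{equation}\label{graphEst}
a^m|\nabla^mv|\le C_m\sup_{P(p,t;a)}|v|\qquad\text{on }P(p,t;a/2).
\end{equation}

\section{Constants}

\begin{itemize}
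\item $n=N-1$ is the dimension of the hypersurfaces.
\item $\lambda$ bounds the area ratios, and $T_\pm$ bound the maximal times; see \eqref{standing}.
\item $\Lambda$ bounds $|H|$ locally and $\iint u$ globally, in the definition of $\cl P_\Lambda$.
\item $\delta_0$ and $\theta_0$ are the constants of lemma \ref{gap}.
\item For $n\ge7$,
$$\kappa_n=\frac{n-2}2-\sqrt{\frac{(n-2)^2}4-(n-1)} .$$
Thus $\kappa_7=2$, $\kappa_8=3-\sqrt2$, and $\kappa_n\searrow1$ as $n\to\infty$.
\end{itemize}

\end{document}
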